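\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\vol}{\mathsf{vol}}
\newcommand{\SU}{\mathsf{SU}}
\newcommand{\PU}{\mathsf{PU}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Measure rigidity and character varieties]{Measure rigidity for monodromy groups on character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a non-atomic ergodic invariant measure of a group of $C^1$ diffeomorphisms has full dimension, unless the derivative preserves a measure on a Grassmann bundle. Zero Lyapunov exponents are allowed. As a consequence, for the monodromy group of any non-isotrivial family of curves of genus at least three, every ergodic invariant measure on the $\SU(r)$-character variety is finite, symplectic, or carried by a fixed proper analytic subset. This includes all lattice Veech groups and all Kodaira fibrations. For symmetric random walks, we also remove the hyperbolicity hypothesis from the classification of stationary measures of Brown, Eskin, Filip and Rodriguez Hertz.
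\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $\Sigma$ be a closed oriented surface of genus $g\ge2$ and $K$ a compact connected semisimple Lie group. The mapping class group acts on each connected component $\XX$ of $\mathsf{Hom}(\pi_1\Sigma,K)/K$. The classes whose centralizer is the center of $K$ form a dense connected symplectic manifold $\XX^\circ$ of finite volume, whose dimension we denote by $2d$. The normalized volume $\vol$ is invariant, and it is ergodic by Goldman \cite{Go} and Pickrell--Xia \cite{PX}.

Forni and Goldman \cite{FG} suspended this action over the Teichm\"uller flow. Over a Teichm\"uller curve, the $\mathsf{SL}(2,\R)$-invariant measures of the suspension correspond to the measures on $\XX$ invariant under the Veech group. Forni, Goldman, Lawton and Matheus \cite{FGLM} studied two such measures, given by special $\SU(2)$-characters of the Eierlegende Wollmilchsau and the Platypus. They showed that the fiber Lyapunov exponents are nonzero and that the action is uniformly expanding at these characters. Expansion is the usual starting point for a classification of invariant measures. The purpose of this paper is to give such a classification, for arbitrary algebraic families.

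Consider a non-isotrivial family of smooth projective curves of genus $g$ over a smooth connected quasiprojective curve $B$. Let $\Gamma$ be its monodromy group in the mapping class group. Each point $z$ of the universal cover $\widetilde B$ determines a Hodge star operator $J_z$ on $\mathsf T_\rho\XX^\circ=\mathsf H^1(\Sigma,\mathfrak k_{\mathsf{Ad}\rho})$. Define the \emph{splitting locus} $\ZZ$ to be the union of $\XX\setminus\XX^\circ$ and the set of $\rho\in\XX^\circ$ at which some non-scalar endomorphism commutes with all the $J_z$. It is closed and $\Gamma$-invariant, and $\ZZ\cap\XX^\circ$ is real-analytic.

Our first theorem classifies the invariant measures off this locus.

\begin{theorem}\label{thm:char}
Let $\Gamma$ be the monodromy group of a non-isotrivial family.
\begin{enumerate}
\item[(a)] Every ergodic $\Gamma$-invariant probability measure $\nu$ on $\XX$ with $\nu(\ZZ)=0$ is finitely supported or equal to $\vol$.
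\item[(b)] If $K=\SU(r)$ or $\PU(r)$ and $g\ge3$, then $\ZZ\cap\XX^\circ$ is a proper analytic subset of $\XX^\circ$.
\end{enumerate}
\end{theorem}

A lattice Veech group is, up to finite index, such a monodromy group. So the theorem applies to both surfaces of \cite{FGLM}. The characters studied there lie in $\ZZ$, since their tangent spaces split into three blocks.

Earlier classifications of orbit closures or measures on character varieties, such as \cite{PrX,CDM,BM}, use Dehn twists. A family over a complete base has no degenerations to supply twists, and we use none. For general families, Katzarkov, Pantev and Simpson \cite{KPS} conjectured the existence of Zariski dense orbits on complex character varieties. Banerjee \cite{Ban} proved this, together with ergodicity, for sufficiently ample Lefschetz pencils.

The main ingredient is a rigidity theorem for general group actions. Let a countable group $\Gamma$ act by $C^1$ diffeomorphisms on a Riemannian manifold $M$ of dimension $n\geq 2$. Call an invariant probability measure $\nu$ \emph{totally irreducible} if, for $0<k<n$, no $\Gamma$-invariant probability measure on the bundle of tangent $k$-planes projects to $\nu$.

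\begin{theorem}\label{thm:dim}
Let $\nu$ be ergodic, non-atomic and totally irreducible, with $\log\|D\gamma\|\in L^1(\nu)$ for every $\gamma\in\Gamma$. Then
\[
\lim_{t\to0}\frac{\log\nu(B(x,t))}{\log t}=n\qquad\text{for $\nu$-almost every }x .
\]
\end{theorem}

The closest results are those of Benoist--Quint \cite{BQ} for homogeneous spaces, Brown--Rodriguez Hertz \cite{BRH} for surfaces, and Brown--Eskin--Filip--Rodriguez Hertz \cite{BEFRH} in all dimensions. The last two use invariant manifolds and higher smoothness.

Recall that a probability measure $\mu$ on diffeomorphisms is \emph{uniformly expanding in dimension $k$} if, for some $N$, the $\mu^{*N}$-average of the logarithmic volume expansion of a tangent $k$-plane has a positive lower bound over all planes. It is proved in \cite{BEFRH} that, for a volume-preserving walk with uniform expansion in all dimensions, an ergodic stationary measure \emph{with no zero exponents} is finitely supported or absolutely continuous. For symmetric walks this restriction can be dropped.

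\begin{theorem}\label{thm:stat}
Let $\mu$ be a finitely supported symmetric probability measure on the volume-preserving $C^\infty$ diffeomorphisms of a closed connected manifold of dimension $n\ge2$. Suppose that $\mu$ is uniformly expanding in dimensions $1,\dots,n-1$. Then every ergodic stationary measure is finitely supported or absolutely continuous.
\end{theorem}

The Lyapunov spectrum of a symmetric walk over an invariant measure is symmetric. So in odd dimensions a zero exponent is always present.

To prove Theorem \ref{thm:dim} we magnify $\nu$ and obtain random measures on the tangent spaces, following Furstenberg and Hochman \cite{Ho}. An entropy inequality shows that these measures are products with respect to almost every Oseledets splitting. A measure that is a product in so many ways must be Lebesgue measure. The inequality is related to the local entropy averages of Hochman--Shmerkin \cite{HS} and to the multislicing of B\'enard--He \cite{BH}. The product structure is analogous to that of Einsiedler--Katok \cite{EK}, and the last step plays the role of the drift argument of \cite{BQ}.

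For Theorem \ref{thm:char}(a), Hodge theory gives total irreducibility, as in \cite{Fo,Fi}. We then pass from full dimension to $\vol$ by showing that a resolvent of the Laplacian of $\XX^\circ$ is superharmonic in $z$. This resembles the superharmonicity of reciprocal energy in \cite{KWZ}. For (b) we degenerate isomonodromy to the Hitchin system, in the spirit of Casale--Davy \cite{CaD}.

We do not classify the measures carried by $\ZZ$, nor the stationary measures on $\XX$. We prove that $\ZZ$ is proper only in the cases listed in (b).

\section{Background}

\subsection{Compatible complex structures}\label{ss:siegel}
Let $(V,\omega)$ be a real symplectic vector space. A compatible complex structure $J$ defines an inner product $\omega(\cdot,J\cdot)$. Fix one such $J$. The others correspond to the inner products
\[
\langle(1-Z)(1+Z)^{-1}\cdot,\cdot\rangle ,
\]
where $Z$ is symmetric, anticommutes with $J$, and has norm less than $1$. This is the bounded model of the Siegel space. A holomorphic family $J_z$ over the unit disc with $J_0=J$ satisfies $\|Z(z)\|\le|z|$ and
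\begin{equation}\label{eq:series}
Z(z)=\sum_{k\ge1}\big(\operatorname{Re}z^k\pm \operatorname{Im}z^k\,J\big)S_k ,
\end{equation}
with the $S_k$ bounded by a universal constant. The derivatives $dJ_z(v)$ lie in $\mathfrak{sp}(V)$, anticommute with $J_z$, and satisfy $dJ_z(iv)=\pm J_z\,dJ_z(v)$. For $v\ne0$ we have $\ker dJ_0(v)=\ker S_1$.

Let $\xi$ be a nonzero tensor on $V$. Along a geodesic of the Siegel space generated by a symmetric $Y$, the second derivative of $\log\|\xi\|$ is
\[
2\big(\|Y\xi\|^2\|\xi\|^2-\langle Y\xi,\xi\rangle^2\big)/\|\xi\|^4 .
\]
Holomorphic maps to the Siegel space are harmonic. Hence $\log\|\xi\|_z$ is subharmonic, and its Laplacian vanishes at $z$ exactly when $\xi$ is an eigenvector of every $dJ_z(v)$. By the Schwarz lemma its hyperbolic gradient is bounded, uniformly in $\xi$ and in the family.

\begin{lemma}\label{lem:lie}
Suppose that no nonzero element of $\mathfrak{sp}(V)$ commutes with all the $J_z$. Then the Lie algebra $\mathfrak a$ generated by the $dJ_z(v)$ is semisimple and contains all the $J_z$.
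\end{lemma}

\begin{proof}
Let $\mathfrak h$ be the Lie algebra generated by the $J_z$. An $\mathfrak h$-invariant subspace is symplectic, so it has an invariant complement. Thus $\mathfrak h$ is reductive. Its center is trivial, so it is semisimple. The $dJ_z(v)$ have the same span as the differences $J_z-J_{z'}$, and $[J_z,dJ_z(v)]=\pm2\,dJ_z(iv)$. So $\mathfrak a$ is an ideal of $\mathfrak h$ of codimension at most one. Therefore $\mathfrak a=\mathfrak h$.
\end{proof}

\subsection{Character varieties}
At each $\rho\in\XX^\circ$, the operators $J_z$ are compatible with the symplectic form and holomorphic in $z$. They are real-analytic in $\rho$ and equivariant under $\pi_1(B)$. Since the family is not isotrivial, $B$ is a hyperbolic surface of finite area. By \S\ref{ss:siegel}, each $\gamma\in\Gamma$ has bounded derivative in the metric defined by any one $J_z$. For the Hodge theory with twisted coefficients, see \cite{FGLM}.

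\section{Sceneries}

In this section and the next, $\nu$ is as in Theorem \ref{thm:dim}. Its lower local dimension is invariant, hence almost everywhere constant, and its upper local dimension is at most $n$. We assume that the lower local dimension is less than $n-\delta$ for some $0<\delta<1$, and derive a contradiction.

After discarding a null set, $M$ is a disjoint union of coordinate balls, which we regard as an open subset of $\R^n$. The balls $B(x,t)$ are now Euclidean.

A \emph{scenery} is a Radon measure $m$ on $\R^n$ whose support contains $0$, taken up to a positive factor. We use the vague topology, after normalizing by a bump function. Write $m-y$ for the translate of $m$ that moves $y$ to the origin. Let $\nu_{x,j}$ be the image of $\nu$ under $y\mapsto2^j(y-x)$.

A probability distribution on sceneries is \emph{unimodular} if it is invariant under dilation by $2$ and satisfies the mass transport identity
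\begin{equation}\label{eq:mtp}
\Ex\int F(m,y)\,dm(y)=\Ex\int F(m-y,-y)\,dm(y)
\end{equation}
for all measurable $F\ge0$ with $F(cm,y)=F(m,y)/c$.

\begin{proposition}\label{prop:scenery}
There is a measurable family of unimodular distributions $\PP_x$ with $(D_x\gamma)_*\PP_x=\PP_{\gamma x}$ almost everywhere, for all $\gamma\in\Gamma$. If $x$ has law $\nu$ and $m$ has law $\PP_x$, then
\begin{enumerate}
\item with positive probability, $m$ is not Lebesgue measure;
\item almost surely, $m$ is not the Dirac mass $\delta_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Weights.} We average over scales with weights that favor the scales at which the density of $\nu$ grows. For $j\geq0$ put
\[
\theta_j(x)=\log_2\max\Big(1,\ \max_{0\le i\le j}2^{ni}\nu\big(B(x,2^{-i})\big)\Big),\qquad D_j=\theta_j-\delta j .
\]
Then $0\le\theta_{j+1}-\theta_j\le n$, and $\limsup D_j=\infty$ almost everywhere. For small $\eps>0$ define
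\begin{gather*}
w_j=\exp\big(\eps(D_j-\max_{i\le j}D_i)\big),\qquad W_j=\eps^2\sum_{i<j}w_i,\\
p_j=2\eps^2w_j(1-W_j)^+,\qquad \bar p_j=\eps^2w_j\mathbf 1_{\{W_j\le2\}} .
\end{gather*}
We have $w_j=1$ infinitely often. Therefore $\sum p_j=1+O(\eps^2)$ and $\sum\bar p_j\le3$. Also $p_j\le2\eps^2$ and $|p_{j+1}-p_j|\le C\eps\bar p_j$.

Suppose that $|\theta_i(x)-\theta_i(y)|\le c$ for all $i\le j$. Then $w_i(y)/w_i(x)$ lies between $e^{-2\eps c}$ and $e^{2\eps c}$ for $i\le j$. So, when $\eps c$ is small,
\begin{equation}\label{eq:stable}
|p_j(x)-p_j(y)|\le C\eps c\,\bar p_j(x).
\end{equation}
This applies when $|y-x|\le R2^{-j}$, with $c$ depending only on $R$ and $n$. It also applies to $y=\gamma x$ for all $j$, with $c$ depending on $\gamma$ and $x$, because $\gamma$ preserves $\nu$ and is bi-Lipschitz near $x$.

Finally, $w_{j+1}-w_j\le\eps w_j(D_{j+1}-D_j)+C\eps^2w_j$. Multiply by $2\eps(1-W_j)^+$ and sum. Summation by parts gives $\sum(1-W_j)^+(w_{j+1}-w_j)\ge-1$, and so
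\begin{equation}\label{eq:drift}
\sum_jp_j(\theta_{j+1}-\theta_j)\ge\delta-C\eps .
\end{equation}

\emph{The limit.} Let $\PP^\eps$ be the image of $\sum_j p_j(x)\,d\nu(x)$ under $(x,j)\mapsto(x,\nu_{x,j})$. Covering by balls of radius $1/2R$ shows that every Radon measure satisfies
\begin{equation}\label{eq:cover}
\int_{|y|\le R}\frac{dm(y)}{m(B(y,1/R))}\le C(R).
\end{equation}
By Fubini's theorem, \eqref{eq:stable} and \eqref{eq:cover}, the $\PP^\eps$-integral of $m(B(0,R))/m(B(0,1/R))$ stays bounded as $\eps\to0$, for each $R$. So the family is tight. Take a limit $\PP$ along a sequence $\eps\to0$. Its first marginal is $\nu$, and we let $\PP_x$ be its conditional measures.

The bound on $p_{j+1}-p_j$ gives invariance under dilation. The weights escape to $j=\infty$, and $\sum_j|p_j(\gamma x)-p_j(x)|\to0$ almost everywhere. Moreover $\nu_{\gamma x,j}$ is the image of $\nu_{x,j}$ under maps that converge locally uniformly to $D_x\gamma$. This gives equivariance.

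To prove \eqref{eq:mtp} it suffices to treat test functions $F(x,m,y)$ that are continuous, uniformly so in $x$, vanish for $|y|>R$, and are bounded by $1/\max\big(m(B(0,1/R)),m(B(y,1/R))\big)$. For these, the inner integrals on both sides are bounded by \eqref{eq:cover}. The left side for $\PP^\eps$ is
\[
\sum_j\iint p_j(x)\,F\big(x,\nu_{x,j},2^j(y-x)\big)\,d\nu(y)\,d\nu(x).
\]
Exchange $x$ and $y$, and then use \eqref{eq:stable}. The result is the right side for $\PP^\eps$, up to an error tending to $0$.

\emph{Proof of} (1). We have $\theta_{j+1}-\theta_j\le\psi(\nu_{x,j})$, where
\[
\psi(m)=\log_2^+\big(2^nm(B(0,1/2))/m(B(0,1))\big).
\]
The function $\psi$ is bounded. At Lebesgue measure it is continuous and equal to $0$. So (1) follows from \eqref{eq:drift}.

\emph{Proof of} (2). Draw a point $y$ from the normalized restriction of $\nu$ to $B(x,2^{-j})$. Since $\nu$ is non-atomic, $y\ne x$ almost surely. Add the line $[y-x]$ to the data $(x,\nu_{x,j})$, and pass to a further limit.

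If $\nu_{x,j}$ is close to $\delta_0$, then the normalized restrictions of $\nu$ to $B(x,2^{-j})$ and to $\gamma^{-1}B(\gamma x,2^{-j})$ are close in total variation. Indeed, both sets lie between two concentric balls of bounded ratio and nearly equal mass. For large $j$, the line $[\gamma y-\gamma x]$ is close to $D_x\gamma[y-x]$. So the limit law of $(x,[y-x])$, restricted to the event $m=\delta_0$, is a $\Gamma$-invariant measure on the bundle of tangent lines. By ergodicity it projects to a multiple of $\nu$. By total irreducibility it is zero.
\end{proof}

\section{Full dimension}

\subsection{Entropy of boxes}
Fix a unimodular distribution and an ellipsoid $U_*$ centered at $0$. For a bounded neighborhood $U$ of $0$, put
\[
f(U)=-\Ex\log\frac{m(U)}{m(U_*)} .
\]
Fix also a splitting $\R^n=E\oplus E'$ and linear coordinates adapted to it. Let $I$ be the set of indices belonging to $E$. For $a\in\R^n$, let $U_a$ be the box $\{|y_i|\le2^{-a_i}\}$.

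\begin{lemma}\label{lem:box}
The function $f$ is finite. If $U\subset RU'$ and $U'\subset RU$, then $|f(U)-f(U')|\le n\log(2R)$.

Suppose that, with positive probability, $m$ is not the product of a measure on $E$ and a measure on $E'$. Then there are constants $c,C>0$ such that, for all $a$,
\[
f(U_a)+f(U_{-a})\ge c\,\Big(\min_{i\in I}a_i-\max_{i\notin I}a_i\Big)-C .
\]
\end{lemma}

\begin{proof}
On each coordinate axis choose a random nested sequence of dyadic partitions, whose law is invariant under translations and doubling. Make these choices independently of each other and of $m$. For $a\in\Z^n$ we obtain a partition into \emph{$a$-cells} with sides $2^{-a_i}$. Let $C_a$ be the cell containing $0$.

Apply \eqref{eq:mtp} to functions with the factor $\mathbf 1_{C_b}(y)/m(C_b)$, averaged over the partitions. This shows that the joint law of $m$ and the partitions does not change if the origin is moved to a point drawn from $m|_{C_b}$. Put
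\[
\Phi(a)=-\Ex\log\big(m(C_a)/m(C_0)\big).
\]
It follows that, for $a\ge b$, the difference $\Phi(a)-\Phi(b)$ is the mean entropy of the partition into $a$-cells for the normalized measure $m|_{C_b}$. In particular $\Phi$ is finite. Dilation invariance gives $\Phi(a+\mathbf1)=\Phi(a)+\alpha$, where $\mathbf 1=(1,\dots,1)$ and $0\le\alpha\le n\log2$.

Let $C_a^+$ be the union of $C_a$ and its neighboring cells. Then $C_a\subset U_a\subset C_a^+$, and \eqref{eq:mtp} gives $\Ex\,[m(C_a^+)/m(C_a)]\le3^n$. Hence $f$ is finite and $f(U_a)-\Phi(a)$ is bounded. The function $f$ is decreasing and satisfies $f(U/2)=f(U)+\alpha$. This proves the first assertion.

For $\ell\ge1$ and a set $S$ of indices, put
\[
\iota_\ell(S)=\Phi(\ell\mathbf1_S)+\Phi(\ell\mathbf1_{S^c})-\Phi(\ell\mathbf1).
\]
This is the mean mutual information, under $m|_{C_0}$, between the first $\ell$ digits of the coordinates in $S$ and those of the other coordinates. So $\iota_\ell(S)\ge0$. If $\iota_\ell(I)=0$ for all $\ell$, then $m|_{C_0}$ is almost surely a product. By dilation invariance so is $m$. Thus we may fix $\ell$ with $\iota_\ell(I)>0$.

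Rounding $a$ changes $f(U_{\pm a})$ by a bounded amount, and adding a multiple of $\mathbf1$ does not change $\Phi(a)+\Phi(-a)$. So we may assume that the $a_i$ are multiples of $\ell$ between $0$ and $N\ell$. Let $S_j=\{i:a_i\ge j\ell\}$ and $a^j=\min(a,j\ell\mathbf1)$.

The difference $\Phi(a^j)-\Phi(a^{j-1})$ is the entropy of the next $\ell$ digits of the coordinates in $S_j$, given the $a^{j-1}$-cell. Conditioning on the finer $(j-1)\ell\mathbf1$-cell can only decrease this entropy, and doing so yields $\Phi(\ell\mathbf1_{S_j})$. Summing over $j$, and applying the same bound to $N\ell\mathbf1-a$, we get
\[
\Phi(a)\ge\sum_{j=1}^N\Phi(\ell\mathbf1_{S_j}),\qquad
\Phi(-a)+N\ell\alpha\ge\sum_{j=1}^N\Phi(\ell\mathbf1_{S_j^c}).
\]
Hence $\Phi(a)+\Phi(-a)\ge\sum_j\iota_\ell(S_j)$. At least $(\min_Ia_i-\max_{I^c}a_i)/\ell$ of the sets $S_j$ equal $I$, and the lemma follows.
\end{proof}

\subsection{Product structure}
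Choose a probability measure $\mu$ of full support on $\Gamma$ such that $\log^+\|(D_x\gamma)^{\pm1}\|$ is integrable for $\mu\times\nu$. Consider the two-sided skew product on $\Gamma^\Z\times M$ with the ergodic measure $\mu^\Z\times\nu$. Let $A_k$, $k\in\Z$, be its derivative cocycle, and $\lambda_1>\lambda_2>\cdots$ its distinct Lyapunov exponents.

By Ledrappier's theorem \cite{Le}, if all exponents coincide then an invariant measure on the bundle of tangent lines projects to $\nu$. So there are at least two exponents. Let $E$ be the Oseledets space of $\lambda_1$ and $E'$ the sum of the others. The space $E$ depends only on $x$ and the past, while $E'$ depends only on $x$ and the future. Given $x$, they are independent.

\begin{proposition}\label{prop:product}
For almost every $x$ and almost every trajectory, $\PP_x$-almost every $m$ is a product with respect to $E\oplus E'$.
\end{proposition}

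\begin{proof}
Let $U_x$ be the Riemannian unit ball in $\mathsf T_xM$. Let $f_x$ be the function $f$ for $\PP_x$, with $U_*=U_x$. Write $x_k$ for the position at time $k$. Equivariance gives
\[
f_x(A_k^{-1}U_{x_k})=-f_{x_k}(A_kU_x).
\]
Since the skew product preserves the measure, the function
\[
b_k=\frac1k\Big(f_x(A_k^{-1}U_{x_k})+f_x(A_{-k}^{-1}U_{x_{-k}})\Big)
\]
has mean zero. By the first part of Lemma \ref{lem:box}, $|b_k|$ is dominated by Birkhoff averages of an integrable function. So the $b_k$ are uniformly integrable, and $\liminf b_k$ has mean at most zero.

Choose coordinates adapted to the full Oseledets splitting. Let $a_i$ be $k/\log2$ times the exponent of the $i$th coordinate. By the Oseledets theorem, $A_k^{-1}U_{x_k}$ and $A_{-k}^{-1}U_{x_{-k}}$ agree with $U_a$ and $U_{-a}$ up to factors $e^{o(k)}$. The proof of Lemma \ref{lem:box} shows that $f_x(U_a)+f_x(U_{-a})$ is always bounded below, so $\liminf b_k\ge0$. If $m$ is not almost surely a product, the lemma gives $\liminf b_k\ge c(\lambda_1-\lambda_2)/\log 2>0$. This can happen only on a null set.
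\end{proof}

\subsection{Proof of Theorem \ref{thm:dim}}
Any subspace of $\mathsf T_xM$ that depends measurably and equivariantly on $(x,m)$ is almost surely $0$ or $\R^n$. Otherwise its law would contradict ergodicity and total irreducibility. By Proposition \ref{prop:scenery}(2), the support of $m$ therefore spans $\R^n$.

Let $\Lambda(m)$ be the closed group of translations that preserve $m$ up to a scalar. Take a typical pair $(x,m)$, a typical future with space $E'$, and two independent typical pasts with spaces $E_1,E_2$. By Proposition \ref{prop:product} and Fubini's theorem, $m$ is a product for both $E_1\oplus E'$ and $E_2\oplus E'$. Let $m_1'$ and $m_2'$ be its factors on $E'$. Let $s_i\colon\R^n/E'\to E_i$ be the linear sections, and put $L=s_1-s_2$.

The conditional measure of $m$ on the fiber over $t\in\R^n/E'$ is proportional to $m_i'$ translated by $s_i(t)$, for both $i=1,2$. So, for almost every $t$, the translate of $m_1'$ by $Lt$ is proportional to $m_2'$. Hence $L(t-t')\in\Lambda(m)$ for almost all $t,t'$. Since $\Lambda(m)$ is closed, this holds for all $t,t'$ in the projection of the support of $m$. That projection contains $0$ and spans $\R^n/E'$. Therefore
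\[
\operatorname{im}L\subset\operatorname{span}\Lambda(m).
\]

Suppose that $\Lambda(m)=0$ with positive probability. By ergodicity this event has positive $\PP_x$-measure for almost every $x$. Then $E_1=E_2$ almost surely, so $E$ is a function of $x$ alone. It is an invariant subbundle, which contradicts total irreducibility.

Thus $\Lambda(m)$ spans $\R^n$ almost surely, and its covering radius is finite. This radius doubles under dilation while its law is unchanged, so it is zero. Hence $\Lambda(m)=\R^n$ and $dm=e^{\langle\xi,y\rangle}dy$ for some $\xi$. Dilation invariance again forces $\xi=0$. So $m$ is almost surely Lebesgue measure, contrary to Proposition \ref{prop:scenery}(1).\qed

\subsection{Proof of Theorem \ref{thm:stat}}
We use two results. First, under uniform expansion in dimensions $1,\dots,n-1$, every stationary measure is invariant \cite[\S1.1]{BEFRH}. Second, under uniform expansion in dimension $n-1$, the operator $\mathcal G\phi=\int\phi\circ\gamma\,d\mu(\gamma)$ has essential spectral radius less than $1$ on the Sobolev space $H^s$, for small $s>0$ \cite[Theorem 1.1]{DD}.

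Let $\nu$ be ergodic and stationary, hence invariant, and not finitely supported. Then $\nu$ is non-atomic. Since $\mu$ is symmetric, the mean logarithmic expansion of any invariant measure on $k$-planes is zero. So uniform expansion implies that $\nu$ is totally irreducible. By Theorem \ref{thm:dim}, some nonzero restriction $\nu'$ of $\nu$ has finite $(n-2s)$-energy, and hence lies in $H^{-s}$.

The operator $\mathcal G$ is a self-adjoint contraction of $L^2$. So its eigenvalues on $H^s$ are semisimple and lie in $[-1,1]$. Its Ces\`aro averages therefore converge on $H^s$ to the $L^2$-orthogonal projection onto a finite-dimensional space of invariant functions. By duality, the Ces\`aro averages of $\nu'$ converge to a measure with an $L^2$ density. By the ergodic theorem they also converge to a nonzero multiple of $\nu$.\qed

\section{Invariant measures on character varieties}

We return to the monodromy group $\Gamma$ of a non-isotrivial family.

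\subsection{Invariant tensors}

\begin{lemma}\label{lem:average}
Let $\eta$ be a $\Gamma$-invariant probability measure on the bundle of lines in a tensor bundle of $\XX^\circ$. Then $\eta$-almost every line is preserved by all the operators $dJ_z(v)$.
\end{lemma}

\begin{proof}
Fix $z_0$ and put $u(z)=\int\log(\|\xi\|_z/\|\xi\|_{z_0})\,d\eta(\R\xi)$. By \S\ref{ss:siegel}, $u$ is subharmonic on $\widetilde B$ with bounded gradient. Deck transformations change $u$ by constants, so $du$ descends to a bounded form on $B$. The cusps of $B$ are cut off by arbitrarily short curves, so $\int_B\Delta u=0$ by Stokes' theorem. Therefore $\log\|\xi\|_z$ is harmonic for almost every $\xi$, and \S\ref{ss:siegel} applies.
\end{proof}

\subsection{The resolvent}

\begin{proposition}\label{prop:resolvent}
Suppose that $\vol(\ZZ)=0$. Let $\nu$ be a $\Gamma$-invariant probability measure on $\XX^\circ$ that vanishes on sets of Hausdorff dimension at most $2d-2$. Then $\nu=\vol$.
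\end{proposition}

\begin{proof}
For $h\in C_c^\infty(\XX^\circ)$, let $X_h$ be its Hamiltonian vector field and put $q(h)=\int h^2\,d(\vol+\nu)$. Define
\[
\varphi(z)=\sup_h\Big(2\int h\,d\vol-q(h)-\int\|X_h\|_z^2\,d\vol\Big).
\]
Then $0\le\varphi\le1$, and $\varphi$ descends to $B$. We show that it is superharmonic.

Center a disc coordinate $z$ at an arbitrary point, and write $J=J_0$. Let $\mathcal H$ be the space of $L^2$ vector fields with the inner product at $z=0$. By \eqref{eq:series}, $Z(z)$ is a convergent series of bounded operators on $\mathcal H$. Let $\mathcal K$ be the completion of $C^\infty_c$ for the norm $(q(h)+\|X_h\|^2)^{1/2}$. As a topological vector space it does not depend on the center. Let $D\colon\mathcal K\to\mathcal H$ extend $h\mapsto X_h$, and let $h_0\in\mathcal K$ represent the functional $\int h\,d\vol$.

The supremum is attained at $h_z=(1+T(z))^{-1}h_0$, where
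\[
T(z)=D^*\big((1-Z)(1+Z)^{-1}-1\big)D=D^*(-2Z+2Z^2)D+O(|z|^3).
\]
With $\xi=Dh_0$, we get
\[
\varphi(z)=\langle h_z,h_0\rangle=\varphi(0)+2\langle Z\xi,\xi\rangle-2\|Z\xi\|^2+4\|D^*Z\xi\|^2+O(|z|^3).
\]
The term $\langle Z\xi,\xi\rangle$ is harmonic. Put $\beta=S_1\xi$, $k_1=D^*\beta$ and $k_2=D^*J\beta$. Then
\[
\Delta\varphi(0)=-8\big(\|\beta\|^2-\|k_1\|^2-\|k_2\|^2\big).
\]
The Poisson bracket of two compactly supported functions has integral zero. This says that the image of $D$ is orthogonal to its image under $J$. Moreover $\langle\beta,Dk_1\rangle=\|k_1\|^2$ and $\langle\beta,JDk_2\rangle=-\|k_2\|^2$. Expanding the square gives
\begin{equation}\label{eq:square}
\Delta\varphi(0)=-8\big(\|\beta-Dk_1+JDk_2\|^2+q(k_1)+q(k_2)\big)\le0 .
\end{equation}

A bounded superharmonic function on $B$ is constant, so \eqref{eq:square} vanishes. If $q(k_i)=0$, then $k_i$ is zero in $L^2(\vol)$, and so $Dk_i=0$. Hence $\beta=0$, and the derivative of $h_z$ at $0$ vanishes. The center was arbitrary. Therefore the maximizer $h$ is independent of $z$, and at almost every point $X_h$ is annihilated by all the $dJ_z(v)$. By Lemma \ref{lem:lie}, $X_h=0$ almost everywhere. Since $\XX^\circ$ is connected, the image of $h$ in $L^2(\vol)$ is a constant $c$.

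Approximate $h$ in $\mathcal K$ by smooth functions. They converge to $c$ in $H^1_{\rm loc}$. So a subsequence converges to $c$ outside a set of capacity zero, and such a set has dimension at most $2d-2$ \cite[Chapter 4]{EG}. Thus $h=c$ in $L^2(\nu)$ as well. The equation for the maximizer now reads $c(\vol+\nu)=\vol$, which gives $\nu=\vol$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:char}(a)}
Let $\nu$ be ergodic with $\nu(\ZZ)=0$. If it has an atom, it is finitely supported. So suppose that it is non-atomic.

Let $\eta$ be an invariant measure on $k$-planes projecting to $\nu$. By Lemma \ref{lem:average}, applied to $k$th exterior powers, almost every plane is preserved by all the $dJ_z(v)$. By Lemma \ref{lem:lie} it is preserved by all the $J_z$. It is then symplectic, and the symplectic projection onto it commutes with all the $J_z$. Off $\ZZ$ this forces $k=0$ or $k=2d$. Hence $\nu$ is totally irreducible.

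By Theorem \ref{thm:dim}, $\nu$ vanishes on sets of Hausdorff dimension less than $2d$. Since $\nu(\ZZ)=0$, the analytic set $\ZZ\cap\XX^\circ$ is proper, so $\vol(\ZZ)=0$. Proposition \ref{prop:resolvent} gives $\nu=\vol$.\qed

\section{The splitting locus}

In this section we prove Theorem \ref{thm:char}(b). The question depends only on adjoint representations, so we may take $K=\PU(r)$.

\subsection{Degeneration to the Hitchin system}
Choose a coordinate $z$ on $\widetilde B$ such that the Kodaira--Spencer class $\tau$ at $z=0$ is nonzero. Let $C$ be the curve at $z=0$ and $\kappa$ its canonical bundle, so that $\tau\in\mathsf H^0(C,\kappa^2)^*$. Let $N$ be the moduli space of regularly stable $\mathsf{PGL}(r,\C)$-bundles on $C$ that corresponds to $\XX^\circ$.

Take a local universal family of bundles on the nearby curves, with parameter $w$ in a ball $\Omega\subset\C^d$. Choose a holomorphic family of connections $\nabla_{z,w}$ on them. Every connection is $\nabla_{z,w}+p$ for a Higgs field $p\in\C^d$. At $z=0$, monodromy identifies $\Omega\times\C^d$ locally with the complex character variety. The unitary connections form a maximally totally real analytic submanifold.

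Isomonodromy is a holomorphic differential equation for $(w(z),p(z))$. Let $F_z$ be the kernel of the differential of $(w,p)\mapsto w(z)$. At a unitary point, $F_z$ is the Hodge subspace $\mathsf H^{1,0}$, an eigenspace of $J_z$. Let $\CC(w,p)$ be the algebra of endomorphisms of the tangent space that preserve $F_z$ for all small $z$. By Taylor expansion in $z$, it is defined by linear equations with coefficients holomorphic on $\Omega\times\C^d$. At unitary points it contains the commutant of the $J_z$.

Substitute $p=s/\lambda$ and $z=\lambda t$. The resulting equation for $(w,s)$ is holomorphic in $\lambda\in\C$. At $\lambda=0$ it is, up to a nonzero constant, the Hamiltonian flow $\phi_t$ on $\mathsf T^*N$ of the quadratic Hitchin function $H$ associated with $\tau$; see \cite{BZF,Ch}. We obtain algebras $\CC_\lambda$, conjugate to $\CC$ for $\lambda\ne0$. The algebra $\CC_0(x)$ consists of the endomorphisms of $\mathsf T_x(\mathsf T^*N)$ that preserve, for all small $t$, the pullback by $\phi_t$ of the vertical tangent space.

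The algebra $\CC_0$ is not scalar. Let $\vartheta$ be the Liouville form and $\mathbf e$ the Euler vector field. Where $H\neq0$, the plane spanned by $\mathbf e$ and $X_H$ is symplectic and invariant under the flow. Its symplectic complement is $\ker dH\cap\ker\vartheta$. Let $P_0$ be the projection onto the plane along this complement. The vertical space contains $\mathbf e$ and lies in $\ker\vartheta$, so $P_0$ preserves it. Thus $P_0\in\CC_0$. The distribution $\ker P_0$ is not integrable, because $\vartheta$ vanishes on it and $d\vartheta$ does not.

\begin{proposition}\label{prop:hitchin}
For $x$ in a dense subset of $\mathsf T^*N$, the algebra $\CC_0(x)$ is spanned by $1$ and $P_0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:char}(b)]
By semicontinuity, the generic dimension of $\CC$ is at most two. Suppose that $\ZZ=\XX$. Then the generic dimension is two. Near a point $(x,0)$ given by Proposition \ref{prop:hitchin}, the algebras $\CC_\lambda$ form a holomorphic bundle. So they contain idempotents $P_\lambda$ of rank two converging to $P_0$, and $\ker P_\lambda$ is not integrable for small $\lambda$.

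These conditions are the nonvanishing of holomorphic quantities, so they hold at almost every unitary point of the chart. There the commutant of the $J_z$ is a real form of $\CC$. It is therefore spanned by $1$ and its unique idempotent $P$ of rank two. By analyticity this describes the commutant on an invariant open set of full volume. Uniqueness shows that $P$ is $\Gamma$-invariant and self-adjoint for $\omega$. In particular the commutant meets $\mathfrak{sp}$ trivially, and Lemma \ref{lem:lie} applies.

The Frobenius tensor $\Psi\colon\Lambda^2\ker P\to\operatorname{im}P$ is a $\Gamma$-invariant tensor of order three. It is nonzero on a set of positive volume. Apply Lemma \ref{lem:average} to the volume on that set and the line $\R\Psi$. The semisimple algebra $\mathfrak a$ preserves this line, so it annihilates $\Psi$. As $J_z\in\mathfrak a$, the tensor $\Psi$ is fixed by $\exp(\pi J_z)=-1$. This is impossible for a nonzero tensor of odd order.
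\end{proof}

\subsection{Spectral curves}
We recall the Hitchin system \cite{Hi,BNR}. Its base is $A=\bigoplus_{j=2}^r\mathsf H^0(C,\kappa^j)$, of dimension $d$. A point $u=(a_j)$ defines the spectral curve $S_u$ with equation
\[
\chi_u(y)=y^r+a_2y^{r-2}+\dots+a_r=0 .
\]
Up to a constant, $H=\tau(a_2)$, so we regard $\tau=dH$ as an element of $A^*$. The Hitchin map is finite on a general cotangent space of $N$. Its general fiber compactifies to an abelian variety $\mathcal P_u$, isogenous to the Prym variety of $S_u\to C$.

Let $I_c(u)$ be the period of the tautological form along a cycle $c$ of $S_u$. Locally over $A$, the fibration is the quotient of $A\times A^*$ by the forms $dI_c$, where $c$ runs over a lattice $\Lambda\cong \mathsf H_1(\mathcal P_u,\Z)$ of Prym cycles. In these coordinates
\[
\phi_t(u,\theta)=(u,\theta+t\tau).
\]
By Baraglia \cite{Bar}, the monodromy on $\Lambda$ is Zariski dense in the symplectic group. So $\mathcal P_u$ is simple for very general $u$.

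Extend $I_c$ linearly to $c\in\Lambda_\C$. At a fixed $u$, consider the following spaces of symmetric maps $A\to A^*$:
\[
\LL=\{\Hess I_c:dI_c\in\C\tau\},\qquad\LL_0=\{\Hess I_c:dI_c=0\}.
\]
Let $e=(ja_j)\in A$ be the Euler vector at $u$. The periods are weighted homogeneous of degree one. Differentiating Euler's identity gives
\begin{equation}\label{eq:euler}
(\Hess I_c)\,e=-t\tau\qquad\text{when }dI_c=t\tau .
\end{equation}
So the elements of $\LL_0$ are forms on $\bar A=A/\C e$.

\begin{lemma}\label{lem:cubic}
For general $u$, the space $\LL_0$ contains forms that are nondegenerate on $\bar A$. Any endomorphism of $\bar A$ that commutes with $\sigma^{-1}\sigma'$, for all $\sigma,\sigma'\in\LL_0$ with $\sigma$ nondegenerate, is scalar.
\end{lemma}

\begin{proof}
Let $\mathcal R$ be the set of $2r(r-1)(g-1)$ ramification points of $S_u\to C$. For $\xi\in\mathcal R$ and $v\in A$, let $\ell_\xi(v)$ be the value at $\xi$ of the variation of $\chi_u$ in the direction $v$. The cycles with $dI_c=0$ are dual to holomorphic Prym differentials, which are parametrized by $\eta\in A$. The second variation of the tautological form has a double pole at each $\xi$, with coefficient a nonzero multiple of $\ell_\xi^2$. The bilinear relations then give the Donagi--Markman cubic \cite{Bal}: the space $\LL_0$ consists of the forms
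\[
\sigma_\eta=\sum_{\xi\in\mathcal R}n_\xi\,\ell_\xi(\eta)\,\ell_\xi^2\qquad(\eta\in A),
\]
with constants $n_\xi\ne0$.

A variation that vanishes on $\mathcal R$ is $\partial_y\chi_u$ times a section of $\kappa$ on $S_u$. These sections form the space $\mathsf H^0(C,\kappa)\oplus\C y$. The absence of a term $y^{r-1}$ leaves only the multiples of $e$. So the $\ell_\xi$ span $\bar A^*$, which has dimension $d-1$.

We claim that any $d-1$ of them are independent. Fix general $a_2,\dots,a_{r-1}$ and vary $a_r$. Then $\mathcal R$ is a general divisor of the linear system spanned by $\chi_u-a_r$ and $\mathsf H^0(C,\kappa^r)$, on the fixed irreducible curve $\partial_y\chi_u=0$. This system is birational: $\kappa^r$ is very ample because $g\ge3$, and a general polynomial has distinct critical values. The monodromy of a general hyperplane section is the full symmetric group \cite[Chapter III, \S1]{ACGH}. So the rank of a subset of the $\ell_\xi$ depends only on its size. This proves the claim.

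Since $d=(r^2-1)(g-1)$, we have
\[
2(d-1)-|\mathcal R|=2(r-1)(g-1)-2\ge2,\qquad|\mathcal R|\ge d .
\]
Choose $\mathcal B\subset\mathcal R$ with $d-1$ elements. Its complement has at most $d-3$ elements. So any two of the $\ell_\xi$ with $\xi\in\mathcal B$ remain independent on the common kernel of the $\ell_\xi$ with $\xi\notin\mathcal B$. For general $\eta,\eta'$ in this kernel, the forms $\sigma_\eta,\sigma_{\eta'}$ are diagonal in the basis $\mathcal B$. The first is nondegenerate, and $\sigma_\eta^{-1}\sigma_{\eta'}$ has the distinct eigenvalues $\ell_\xi(\eta')/\ell_\xi(\eta)$.

Thus every $\ell_\xi$ is an eigenvector of the transpose of a commuting endomorphism. There are at least $d$ of them, in general position, so the endomorphism is scalar.
\end{proof}

\subsection{Proof of Proposition \ref{prop:hitchin}}
Let $x=(u,\theta_0)$ be very general, with $H(u)\ne0$. The vertical tangent space at $(u,\theta)$ is the graph of a map $M(\theta)\colon A\to A^*$, which is meromorphic in $\theta$ and regular at $\theta_0$. It satisfies
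\[
M(\theta+dI_c)=M(\theta)+\Hess I_c\qquad(c\in\Lambda).
\]
Let $T\in\CC_0(x)$. In our coordinates $D\phi_t$ is the identity, so $T$ preserves the graph of $M(\theta_0+t\tau)$ for all $t$.

\emph{First, $T$ preserves the graph of $M(\theta_0)+\sigma$ for every $\sigma\in\LL$.} The function
\[
\widehat M(c)=M(\theta_0+dI_c)-\Hess I_c
\]
is defined on $\mathcal P^\natural=\Lambda_\C/\Lambda$, the universal vector extension of $\mathcal P_u$. It is meromorphic, and affine along the fibers over $\mathcal P_u$, so it is rational. Choose $c_1$ with $dI_{c_1}=\tau$ and put $\sigma_1=\Hess I_{c_1}$. Then $M(\theta_0+t\tau)=\widehat M(tc_1)+t\sigma_1$.

The subgroup $\{(tc_1,t)\}$ is Zariski dense in $\mathcal P^\natural\times\C$. Indeed, its closure maps onto the simple variety $\mathcal P_u$, so the quotient by the closure is a vector group. A homomorphism $\mathcal P^\natural\to\C$ is a linear form vanishing on $\Lambda$, hence zero. So every homomorphism $\mathcal P^\natural\times\C\to\C$ that vanishes on the subgroup is zero, and the quotient is trivial.

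Therefore $T$ preserves the graph of $\widehat M(c)+t\sigma_1$ for all $(c,t)$ where this is defined. Taking $dI_c=0$ proves the assertion.

\emph{Next we solve for $T$.} Use the graph of $M(\theta_0)$ as the first coordinate space. Then $T(v,\theta)=(T_{11}v+T_{12}\theta,\,T_{22}\theta)$, and the assertion becomes
\[
\sigma T_{12}\sigma=0,\qquad T_{22}\sigma=\sigma T_{11}\qquad(\sigma\in\LL).
\]
Let $\sigma\in\LL_0$ be nondegenerate on $\bar A$. By \eqref{eq:euler}, $\sigma_1(e,e)=-\tau(e)\ne0$. So $\sigma+t\sigma_1$ is invertible for small $t\ne0$. It follows that $T_{12}=0$ and that $T_{11}$ determines $T_{22}$.

The map $T_{11}$ preserves $\ker\sigma=\C e$. The induced endomorphism of $\bar A$ is scalar by Lemma \ref{lem:cubic}. After subtracting a scalar from $T$, we have $T_{11}v=\alpha(v)e$ for some $\alpha\in A^*$. Then $T_{22}\sigma=0$, so $T_{22}$ vanishes on the annihilator of $e$. If $\tau(v)=0$, then $\sigma_1v$ annihilates $e$ by \eqref{eq:euler}. Hence
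\[
0=T_{22}\sigma_1v=\sigma_1T_{11}v=-\alpha(v)\tau .
\]
So $\alpha$ is a multiple of $\tau$, and $\dim\CC_0(x)\le2$. Since $1$ and $P_0$ lie in $\CC_0(x)$, they span it.\qed

\end{document}
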